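\documentclass[a4paper,11pt]{article}
\title{\bf{Calabi-Yau components and the Jordan-H\"older property}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}

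\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{step}{Step}

\begin{document}

\maketitle

\begin{abstract}
We construct a smooth projective fourfold whose derived category has two
semiorthogonal decompositions, each consisting of four exceptional objects
and a connected Calabi-Yau category of dimension four. One of these
Calabi-Yau categories is the derived category of a smooth projective
variety, and the other is not. As an application, we find a rational sixfold
with an exceptional collection whose orthogonal is such a non-geometric
Calabi-Yau category.
\end{abstract}

\section{Introduction}

The bounded derived category $D(W)$ of a smooth projective variety $W$ can
often be cut into pieces by a semiorthogonal decomposition. By Orlov's
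formula~\cite{Or}, a blow-up only adds pieces which come from dimension at
most $\dim W-2$. So one hopes that the remaining large pieces are
birational invariants. Kuznetsov~\cite{Ku3} calls the collection of them the
Griffiths component. The most important pieces are the Calabi-Yau
categories. For example, the derived category of a cubic fourfold consists of
three exceptional objects and a Calabi-Yau category of dimension two, and the
cubic is conjectured to be rational exactly when this category is the derived
category of a K3 surface~\cite{Ku1}.

Such a program needs some uniqueness of the pieces. Let us call a
decomposition maximal if none of its components decomposes further.
The Jordan-H\"older property says that the components of a maximal
decomposition are unique up to order and equivalence. It is known to fail, by
the examples of B\"ohning, Graf von Bothmer and Sosna~\cite{BBS}, Bondal and
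Kuznetsov~\cite{Ku2}, Krah~\cite{Kr}, and Haiden and Wu~\cite{HW}.
These examples come from exceptional collections which cannot be extended.
They leave open the following question:

\begin{quote}
``Are the Calabi-Yau components of positive dimension independent of the
choice of a maximal decomposition of $D(W)$?''
\end{quote}

We show that the answer is no, even when $W$ is a single blow-up of a
Calabi-Yau manifold and all the other components are exceptional objects.
Fix a line $L\subset\PP^5$, and take general cubic forms
$a_{00},a_{01},a_{10},a_{11}$ vanishing on $L$. Put
\begin{equation}\label{eqX}
X=\{a_{00}z_0+a_{01}z_1=a_{10}z_0+a_{11}z_1=0\}\subset\PP^1\times\PP^5,
\end{equation}
where $z_0,z_1$ are the coordinates of $\PP^1$. This is a smooth Calabi-Yau
fourfold, and it contains the surface $\PP^1\times L$.
Our main theorem is as follows.

\begin{thm}\label{mt}
Let $\tX$ be the blow-up of $X$ along $\PP^1\times L$. There are maximal
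semiorthogonal decompositions
$$D(\tX)=\langle D(X),E_1,\dots,E_4\rangle
=\langle \sC,E_1',\dots,E_4'\rangle$$
with the following properties:
\begin{itemize}
\item The $E_i$ and $E_i'$ are exceptional objects.
\item $\sC$ is a connected Calabi-Yau category of dimension four.
\item $\sC$ is not equivalent, as a $\CC$-linear triangulated category, to
$D(Y)$ for any smooth projective variety $Y$. In particular
$\sC\not\cong D(X)$.
\end{itemize}
\end{thm}

So the Griffiths component of $\tX$ is a single Calabi-Yau category in both
decompositions, and it depends on the decomposition. In Section~\ref{appl} we
deduce that $\sC$ is the orthogonal of an exceptional collection on a
\emph{rational} sixfold. Hence rationality of an $n$-fold does not force such an
orthogonal, Calabi-Yau of dimension $n-2$, to be the derived category of a variety.

Let us explain the idea. The projection $X\to\PP^5$ contracts a family of
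rational curves, parametrized by a nodal curve $\Gamma=L\cup\Gamma'$.
The part of the family over $L$ gives a functor $F\colon D(L)\to D(X)$, which
is spherical away from the nodes. By Halpern-Leistner and Shipman~\cite{HS},
a decomposition glued along a spherical functor comes back to itself after
four mutations. So we have two different decompositions which agree away from
the nodes. We use one of them at some of the nodes, and the other at the
remaining nodes. The resulting component $\sC$ looks like $D(X)$ locally over
$\PP^5$, but it has monodromy along a loop in the dual graph of $\Gamma$.
The monodromy is detected by a formal deformation of $\sC$ which smooths the
nodes.

The twists that appear are those of Horja~\cite{Ho} and
Anno-Logvinenko~\cite{AL}; the twist at a curve where two $(-1,-1)$-curves
collide was constructed by Toda~\cite{To}. That semiorthogonal decompositions
can be glued over a base is due to Antieau-Elmanto~\cite{AE} and
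Belmans-Okawa-Ricolfi~\cite{BOR}. The closest earlier work is the
preprint~\cite{Min}, which gives a projective Gorenstein fourfold with two
inequivalent indecomposable strongly crepant categorical resolutions.
Our pair $\sC$, $D(X)$ is of a similar nature, since the two agree locally
over the singular sextic $\det(a_{ij})=0$. For Theorem~\ref{mt} it is not
enough to compare them over the sextic. We must exclude all abstract
equivalences, while the Serre functor is a shift and does not see the base.

\section{Gluing of categories along a functor}

\subsection*{Notations and conventions}
\begin{itemize}
\item The ground field is $\CC$. Triangulated categories carry their
enhancements as $\CC$-linear stable $\infty$-categories, and limits of
categories are taken in this sense. All functors are derived. We write
$\Fib=\Cone[-1]$.
\item For a scheme $Z$, we denote by $\dD(Z)$ the unbounded quasi-coherent
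derived category, and by $\Perf(Z)$ the category of perfect complexes.
If $Z$ is smooth and projective, $D(Z)=\Perf(Z)$.
\item In a decomposition $\langle\mathsf{A},\mathsf{B}\rangle$ we have
$\RHom(\mathsf{B},\mathsf{A})=0$.
\item A functor is continuous if it preserves colimits. A localization is a
continuous functor with a fully faithful right adjoint. Precomposition with
a localization is fully faithful on functor categories.
\item A smooth and proper category is Calabi-Yau of dimension $n$ if its
Serre functor is $[n]$. It is connected if $\HH^0=\CC$. A connected Calabi-Yau
category is indecomposable, since any semiorthogonal decomposition of it is
orthogonal, and so gives an idempotent in $\HH^0$.
\item For a scheme $Z$ over $\PP^5$ and an open set $V\subset\PP^5$, we write
$Z_V$ for the preimage of $V$.
\end{itemize}

Here we recall the periodicity of~\cite{HS} in the form we need.
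Let $F\colon\yY\to\xX$ be a continuous functor of presentable stable
categories. Assume that it has a left adjoint $F^L$, and that its right adjoint
$F^R$ is continuous. Put
$$Q=\Cone(\id\to F^RF),\qquad \sigma=\Fib(\id\to FF^L),$$
and let $\theta$ be the composition $F^R\to F^RFF^L\to QF^L$.

\begin{defi}
Let $\tT(F)$ be the category of triples $u=(x,y,f)$, with $x\in\xX$,
$y\in\yY$ and $f\colon x\to Fy$. Thus
$$\RHom(u,u')=\RHom(x,x')\times_{\RHom(x,Fy')}\RHom(y,y').$$
We define functors $\alpha,\beta\colon\tT(F)\to\yY$ by
$$\alpha(u)=\Cone(F^Lx\to y),\qquad
\beta(u)=F^Rx\times_{F^RFy}y=\Fib(F^Rx\to Qy).$$
\end{defi}

\begin{lem}\label{glue}
(i) $\alpha$ has a fully faithful right adjoint, and $u\mapsto x$ is an
equivalence $\ker\alpha\cong\xX$.

(ii) $\beta$ has fully faithful left and right adjoints, and
$u\mapsto\Fib(f)$ is an equivalence $\ker\beta\cong\xX$.

(iii) Assume that $Q$ is an equivalence and $\theta$ is an isomorphism. Then
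$\beta\cong Q\alpha[-1]$, so $\ker\alpha=\ker\beta$. The equivalence of (ii) is
that of (i) followed by $\sigma$. In particular $\sigma$ is an equivalence.
\end{lem}
\begin{proof}
(i) The formula for $\RHom$ shows that $y\mapsto(0,y,0)$ is fully faithful and
right adjoint to $\alpha$. The objects of $\ker\alpha$ are the triples
$(x,F^Lx,\text{unit})$, and $\RHom((x,F^Lx,\text{unit}),u')=\RHom(x,x')$.

(ii) In the same way, $\beta^L(y)=(Fy,y,\id)$ is fully faithful and left
adjoint to $\beta$. Since $\beta$ is continuous it has a right adjoint, which
is fully faithful because $\beta^L$ is. The category $\ker\beta$ is the right
orthogonal of $\beta^L\yY$, so it is equivalent to the quotient
$\tT(F)/\beta^L\yY$. The functor $u\mapsto\Fib(f)$ has kernel $\beta^L\yY$,
and it has the fully faithful left adjoint $x\mapsto(x,0,0)$. So it identifies
this quotient with $\xX$.

(iii) The map $F^Rx\to Qy$ factors as
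$F^Rx\stackrel{\theta}{\to}QF^Lx\to Qy$. This gives
$\beta\cong Q\alpha[-1]$. If $u\in\ker\alpha$, then $f$ is the unit, and
$\Fib(f)=\sigma(x)$.
\end{proof}

\section{A determinantal Calabi-Yau fourfold}\label{geom}

Let $X$ be as in (\ref{eqX}). Let $\Gamma\subset\PP^5$ be the common zero
scheme of the four cubics $a_{ij}$, and put
$S=\{a_{01}=a_{10}=a_{11}=0\}$.

\begin{lem}\label{X}
For a general choice of the $a_{ij}$, the following hold.

(i) $S$ is a smooth surface, and $\Gamma=L\cup\Gamma'$, where $\Gamma'$ is a
smooth irreducible curve meeting $L$ transversally in a set $\Sigma$ of eight
points.

(ii) $X$ is a smooth connected fourfold with $\omega_X\cong\oO_X$, and
$H^j(X,\oO_X)=0$ for $0<j<4$.

(iii) $h^1(X,T_X)\ge182$.
\end{lem}
\begin{proof}
(i) By Bertini's theorem, $S$ is a smooth surface away from $L$. Three general
sections of $N^{\vee}_{L/\PP^5}(3)=\oO_L(2)^{\oplus4}$ are independent at every
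point of $L$, so $S$ is also smooth along $L$. Let $H$ be the hyperplane class
of $S$. The cubics through $L$ give a free linear system in the ample class
$3H-L=2H+(H-L)$. Its general member $\Gamma'$ is smooth, connected and
transversal to $L$. Since $K_S=3H$, we have $L^2=-5$ and $L\cdot\Gamma'=8$.

(ii) At a point outside $L$, the $a_{ij}$ take arbitrary values. So by generic
smoothness, $X$ is smooth of dimension four away from $\PP^1\times L$.
At $(z,p)\in\PP^1\times L$, the differentials of the two equations are
dependent if and only if $\sum w_iz_j\,da_{ij}(p)=0$ for some $w\neq0$.
If $p\notin\Sigma$, the four $da_{ij}(p)$ are independent. If $p\in\Sigma$,
they satisfy one relation $\sum c_{ij}\,da_{ij}(p)=0$, unique up to a scalar.
After a general invertible linear change of the four cubics, the eight matrices
$(c_{ij})$ all have rank two. So smoothness along $\PP^1\times L$ is a
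non-empty open condition on the $a_{ij}$. The remaining claims follow from
adjunction and the Koszul resolution
$$0\to\oO(-2,-6)\to\oO(-1,-3)^{\oplus2}\to\oO\to\oO_X\to0.$$

(iii) This resolution gives $h^0(\oO_X(1,0))=2$, $h^0(\oO_X(0,1))=6$ and
$h^0(\oO_X(1,3))=110$. So the normal bundle of $X$ has $220$ sections, and by
the Euler sequences $T_{\PP^1\times\PP^5}|_X$ has $38$.
\end{proof}

We fix such a choice, and a partition $\Sigma=\Sigma_1\sqcup\Sigma_2$ into two
non-empty sets. Put
$$U_1=\PP^5\setminus\Sigma_2,\qquad U_2=\PP^5\setminus\Sigma_1,\qquad
U=U_1\cap U_2=\PP^5\setminus\Sigma.$$
Then $\PP^5=U_1\cup U_2$. Note that $\Gamma\cap U_1$ and $\Gamma\cap U_2$ are
connected, while $\Gamma\cap U$ has two connected components.

We also need a deformation. Put $R=\CC[[t]]$ and $R_n=R/t^{n+1}$. Take a
cubic $h$ which vanishes at no point of $\Sigma$. Replacing $a_{00}$ by
$a_{00}+th$, we obtain flat deformations $X_n$ and $\Gamma_n$ over $R_n$, with
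$X_0=X$ and $\Gamma_0=\Gamma$. By the choice of $h$, the total space
\begin{equation}\label{total}
\{a_{00}+th=0\}\subset S\times\Spec R
\end{equation}
is regular at every point of $\Gamma$.

On $X_n$, the $i$-th row of the matrix of cubics equals $s_i\cdot(-z_1,z_0)$
for a section $s_i$ of $\oO(-1,3)$. So $\PP^1\times\Gamma_n\subset X_n$ is the
zero scheme of the section $(s_0,s_1)$ of
$$N=\oO(-1,3)^{\oplus2}.$$
This section is regular, since $X_n$ is Cohen-Macaulay and the codimension is
two. Let $q$ denote the projection along $\PP^1$. For an open set
$V\subset\PP^5$, we define
$$\lambda\colon\dD(X_{n,V})\to\dD(\Gamma_{n,V}),\qquad
\lambda(x)=q_{\ast}\bigl(x|_{\PP^1\times\Gamma_{n,V}}\otimes\oO(-1,0)\bigr).$$
It preserves perfect complexes, and commutes with restriction to open sets and
with reduction from $R_n$ to $R_{n-1}$.

Over $U$ we have $\Gamma_{n,U}=L_n^{\circ}\sqcup\Gamma_n'^{\circ}$, where the two
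pieces are supported on $L\setminus\Sigma$ and $\Gamma'\setminus\Sigma$.
Let $i\colon\PP^1\times L_n^{\circ}\to X_{n,U}$ be the closed embedding, and put
$$F_n\colon\dD(L_n^{\circ})\to\dD(X_{n,U}),\qquad
F_n(y)=i_{\ast}(q^{\ast}y\otimes\oO(-1,0)).$$
By Grothendieck duality, its adjoints are
\begin{equation}\label{adj}
F_n^L(x)=\lambda(x)|_{L_n^{\circ}}[1],\qquad
F_n^R(x)=\lambda(x)|_{L_n^{\circ}}\otimes\oO(6)[-2].
\end{equation}
Let $Q_n$, $\theta_n$, $\sigma_n$ be attached to $F_n$ as in the previous
section.

\begin{lem}\label{local}
(i) $Q_n\cong(-)\otimes\oO(6)[-3]$, and $\theta_n$ is an isomorphism.

(ii) $\sigma_n$ is an $R_n$-linear autoequivalence of $\dD(X_{n,U})$. The map
$\sigma_n\to\id$ is an isomorphism over $U\setminus L$, and
$$\lambda\sigma_n\cong\lambda\otimes\oO(-6)[2]\ \text{ on }L_n^{\circ},\qquad
\lambda\sigma_n\cong\lambda\ \text{ on }\Gamma_n'^{\circ}.$$
The functors $\sigma_n$ and these isomorphisms are compatible with reduction
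from $R_n$ to $R_{n-1}$.
\end{lem}
\begin{proof}
We omit the index $n$. Since $i$ is a regular embedding, $i^{!}i_{\ast}$ has a
natural filtration with graded pieces $\wedge^jN[-j]\otimes(-)$, and the unit
is the inclusion of the piece $j=0$. Similarly $i^{\ast}i_{\ast}$ has graded
pieces $\wedge^jN^{\vee}[j]\otimes(-)$, and the counit is the projection to
the piece $j=0$. Taking cohomology along $\PP^1$, the pieces $j=1$ contribute
nothing to $F^RF$ or $F^LF$. The pieces $j=2$ give
$$Q\cong(-)\otimes\oO(6)[-3],\qquad
\Fib(F^LF\to\id)\cong(-)\otimes\oO(-6)[3].$$

It suffices to check that $\theta$ is an isomorphism over an affine open set
$V\subset U\setminus\Gamma'$. Since $X_V$ is closed in $\PP^1\times V$, the
category $\dD(X_V)$ is generated by $\oO$ and $x=\oO(-1,0)$. Both $F^L$ and
$F^R$ kill $\oO$. By (\ref{adj}) we have $F^Lx\cong\oO$ and
$F^Rx\cong\oO(6)[-3]$. Up to an invertible function, the unit $x\to F(\oO)$ is
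the restriction map, because both generate $\Hom(x,F(\oO))$. By the Koszul
resolution, its kernel is isomorphic to
$\Cone(\oO(1,-6)\to\oO(0,-3)^{\oplus2})$, and $F^R$ sends this to $\oO[-1]$.
Hence both maps in
$$\theta_x\colon F^Rx\to F^RF(\oO)\to Q(\oO)$$
are isomorphisms on $H^3$. The two ends are concentrated in degree three, so
$\theta_x$ is an isomorphism. This proves (i).

Now $\sigma$ is an equivalence by Lemma~\ref{glue}(iii). Since $FF^L$ takes
values in objects supported on $\PP^1\times L$, the map $\sigma\to\id$ is an
isomorphism elsewhere. Finally the composition $F^L\to F^LFF^L\to F^L$ is the
identity, so
$$F^L\sigma\cong\Fib(F^LF\to\id)\circ F^L[-1]\cong F^L\otimes\oO(-6)[2].$$
Every construction used here commutes with reduction, since all the schemes
are flat over $R_n$.
\end{proof}

\section{The second decomposition}

In this section $n=0$, and we write $\sigma=\sigma_0$. The functor $F_0$
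extends over the nodes. Namely let $i\colon\PP^1\times L\to X$ be the
embedding, and put
$$F\colon\dD(L)\to\dD(X),\qquad F(y)=i_{\ast}(q^{\ast}y\otimes\oO(-1,0)).$$
The functor $F$ and its two adjoints are continuous, linear over $\PP^5$, and
preserve perfect complexes.

For an open set $V\subset\PP^5$, let $\tT_V$ be the category of triples for
$F\colon\dD(L_V)\to\dD(X_V)$, with its functors $\alpha_V$ and $\beta_V$.
We drop the index when $V=\PP^5$. The category $\tT_V$ is compactly generated,
and its compact objects are the triples with $x$ and $y$ perfect. In particular
compactness is a local condition. By Zariski descent,
\begin{equation}\label{descent}
\tT=\tT_{U_1}\times_{\tT_U}\tT_{U_2}.
\end{equation}
Let $\sT\subset\tT$ be the subcategory of compact objects.

\begin{lem}\label{blowup}
We have $\sT=\langle D(X),D(L)\rangle$ and $D(\tX)=\langle\sT,D(L)\rangle$.
\end{lem}
\begin{proof}
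The triples $(x,0,0)$ and $(0,y[1],0)$ give the first decomposition, and its
gluing bimodule is $\RHom(x,Fy)$. Let $b\colon\tX\to X$ be the blow-up. Let $e$
be the embedding of the exceptional divisor, and $p$ its projection to
$\PP^1\times L$. By~\cite{Or},
$$D(\tX)=\bigl\langle b^{\ast}D(X),\
e_{\ast}p^{\ast}(q^{\ast}D(L)\otimes\oO(-1,0)),\
e_{\ast}p^{\ast}q^{\ast}D(L)\bigr\rangle.$$
Since $b_{\ast}e_{\ast}p^{\ast}=i_{\ast}$, the gluing bimodule of the first two
components is also $\RHom(x,Fy)$. A category with a semiorthogonal
decomposition is determined by its two components and the gluing
bimodule~\cite[\S4]{KL}. So these two components generate a copy of $\sT$.
\end{proof}

Put $\beta'=\beta\otimes\oO(-6)[4]$. By Lemma~\ref{local}(i) and
Lemma~\ref{glue}(iii), we have $\alpha_U\cong\beta'_U$. So by (\ref{descent}),
the functors $\alpha_{U_1}$ and $\beta'_{U_2}$ glue to a functor
$$\gamma\colon\tT\to\dD(L).$$

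\begin{defi}
We define $\cC=\ker\gamma$ and $\sC=\cC\cap\sT$.
\end{defi}

\begin{prop}\label{second}
(i) There is a semiorthogonal decomposition $\sT=\langle D(L),\sC\rangle$, and
$\cC$ is the Ind-completion of $\sC$.

(ii) $\cC$ is equivalent to the category of triples
\begin{equation}\label{triple}
\bigl(x_1\in\dD(X_{U_1}),\quad x_2\in\dD(X_{U_2}),\quad
\sigma(x_1|_U)\cong x_2|_U\bigr),
\end{equation}
and $\sC$ corresponds to those with $x_1$ and $x_2$ perfect.
\end{prop}
\begin{proof}
(i) By Lemma~\ref{glue}, $\alpha_V$ and $\beta'_V$ have fully faithful right
adjoints. These are continuous, because $\alpha_V$ and $\beta'_V$ preserve
compact objects. They commute with tensoring by perfect complexes on $V$, hence
by all objects of $\dD(V)$. So they commute with restriction to smaller open
sets. It follows that the right adjoint $\gamma^R$ is computed factor by factor
in (\ref{descent}). That is, it equals $\alpha^R$ over $U_1$ and $\beta'^R$ over
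$U_2$. In particular it is continuous and fully faithful.

By Lemma~\ref{blowup}, $\sT$ is admissible in $D(\tX)$, so every cohomological
functor of finite type on $\sT$ is representable~\cite{BK}. Hence $\alpha^R$
and $\beta'^R$ send $D(L)$ into $\sT$. Since compactness is local, $\gamma$ and
$\gamma^R$ preserve compact objects. The triangles
$$\Fib(u\to\gamma^R\gamma u)\to u\to\gamma^R\gamma u$$
now give $\tT=\langle\gamma^R\dD(L),\cC\rangle$ and
$\sT=\langle\gamma^RD(L),\sC\rangle$. The projections of the objects of $\sT$
to $\cC$ generate $\cC$, and they lie in $\sC$.

(ii) We have $\cC=\ker\alpha_{U_1}\times_{\ker\alpha_U}\ker\beta_{U_2}$, and
the description follows from Lemma~\ref{glue}. The equivalences there preserve
perfectness in both directions, since their inverses are
$x\mapsto(x,F^Lx,\text{unit})$ and
$x\mapsto\Cone(\beta^L\beta(x,0,0)\to(x,0,0))$.
\end{proof}

Let $\res_1,\res_2,\res$ be the restriction functors from $\cC$ to
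$\dD(X_{U_1})$, $\dD(X_{U_2})$, $\dD(X_U)$. By (\ref{triple}) they are
localizations. Recall that for a smooth quasi-projective variety $Z$, the
endomorphisms of the identity of $\dD(Z)$ are given by
$\HH^j(Z)=\bigoplus_{a+b=j}H^a(Z,\wedge^bT_Z)$, see~\cite{Toe,Sw}.

\begin{prop}\label{HH}
We have $\dim\HH^j(\sC)=\dim\HH^j(X)$ for $j\le2$. In particular $\sC$ is
connected, $\HH^1(\sC)=0$, and $\dim\HH^2(\sC)\ge182$.
\end{prop}
\begin{proof}
By (\ref{triple}) there is a Mayer-Vietoris sequence
$$\cdots\to\HH^j(\sC)\to\HH^j(X_{U_1})\oplus\HH^j(X_{U_2})\to\HH^j(X_U)\to\cdots.$$
Its last map differs from the one for $X$ only by the action of $\sigma$ on
$\HH^j(X_U)$, applied to the first summand. So it suffices to show that this
action is trivial for $j\le2$.

Put $E=\PP^1\times(L\setminus\Sigma)\subset X_U$. The only non-zero local
cohomology sheaf of a vector bundle along $E$ is $\mathcal{H}^2_E$. The sheaf
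$\mathcal{H}^2_E(\oO)$ has an exhaustive filtration with graded pieces
$\det N\otimes\Sym^mN|_E$, $m\ge0$. These are negative along $\PP^1$, so
$H^2_E(X_U,\oO)=0$. Therefore $\HH^j(X_U)\to\HH^j(X_U\setminus E)$ is injective
for $j\le2$. Since $\sigma$ induces the identity of $\dD(X_U\setminus E)$, the
action is trivial.

The last claims follow from Lemma~\ref{X}, using
$h^0(T_X)=h^0(\Omega_X^3)=h^3(\oO_X)=0$.
\end{proof}

\begin{prop}\label{CY}
$\sC$ is Calabi-Yau of dimension four.
\end{prop}
\begin{proof}
We first show that the Serre functor $S_{\sT}$ does not enlarge supports in
$\PP^5$. For $u\in\sT$, the endomorphisms of $u$ over open subsets of $\PP^5$
form a bounded complex with coherent cohomology, whose support is that of $u$.
So if a point $p$ lies in the support of $u$, then
$\RHom(u\otimes\oO_p,u)\neq0$ by Nakayama's lemma. Now suppose that $p$ is not
in the support of $u$. For every $v\in\sT$ supported at $p$ we have
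$\RHom(v,S_{\sT}u)=\RHom(u,v)^{\vee}=0$. So $p$ is not in the support of
$S_{\sT}u$.

The kernel of $\tT\to\tT_V$ is generated by compact objects. Hence the
continuous extension of $S_{\sT}$ induces an endofunctor $S_V$ of $\tT_V$, for
each $V$.

The Serre functor of an admissible subcategory of $\sT$ is $S_{\sT}$ followed
by the right adjoint of the inclusion. For the three subcategories
$\ker\alpha$, $\ker\beta$ and $\cC$, these right adjoints commute with
restriction, by the proof of Proposition~\ref{second}. Over $U_1$, the
subcategories $\cC$ and $\ker\alpha$ coincide. So their Serre functors induce
the same endofunctor of $\ker\alpha_{U_1}$. This endofunctor is $[4]$, because
$\ker\alpha\cong\dD(X)$ and $\omega_X\cong\oO_X$. Over $U_2$ we argue in the
same way with $\ker\beta$. We obtain isomorphisms
$$\res_1\circ S_{\sC}\cong\res_1[4],\qquad
\res_2\circ S_{\sC}\cong\res_2[4].$$
Over $U$ they differ by an automorphism of $\res$, that is, by a unit of
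$H^0(X_U,\oO)$. The complement of $X_U$ has codimension three, so this unit is
a constant. After rescaling one of the isomorphisms, they are homotopic over
$U$, and they glue to $S_{\sC}\cong[4]$.
\end{proof}

\section{Proof of Theorem~\ref{mt}}

By Lemma~\ref{blowup} and Proposition~\ref{second}, we have
$$D(\tX)=\langle D(X),D(L),D(L)\rangle=\langle D(L),\sC,D(L)\rangle.$$
Since $L\cong\PP^1$, each $D(L)$ is generated by an exceptional pair.
Moving $\sC$ to the left by a mutation, we get the two decompositions of the
theorem. They are maximal, since $D(X)$ and $\sC$ are connected Calabi-Yau
categories.

It remains to prove that $\sC$ is not geometric. Assume that
$\sC\cong D(Y)$ for a smooth projective variety $Y$. We derive a contradiction
in four steps. In Steps 1 and 2, we deform $\sC$ and lift the line bundles of
$Y$. In Step 3, we show that the monodromy forces a vanishing for every object
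which lifts. In Step 4, we play the two against each other.

\begin{step}\label{s1}
$H^2(Y,\oO_Y)=0$.
\end{step}
\begin{proof}
The enhancement of $D(Y)$ is unique~\cite{LO}, so
$\HH^{\ast}(Y)\cong\HH^{\ast}(\sC)$. By Propositions~\ref{HH} and~\ref{CY}, $Y$
is a connected fourfold with trivial canonical bundle, and
$h^1(\oO_Y)=h^0(T_Y)=0$. Since $T_Y\cong\Omega_Y^3$, we also have
$h^3(\oO_Y)=0$.

Suppose that $h^2(\oO_Y)>0$. Then $\chi(\oO_Y)\ge3$. By the
Beauville-Bogomolov theorem~\cite{Be}, a finite \'etale cover of $Y$ is a
product of a torus, strict Calabi-Yau manifolds and irreducible symplectic
manifolds. Its holomorphic Euler characteristic is not zero, so it is a strict
Calabi-Yau fourfold, an irreducible symplectic fourfold, or a product of two K3
surfaces. The Euler characteristics are $2$, $3$ and $4$ respectively. Hence
the cover is trivial, and we are in the second or third case. In the second
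case $\dim\HH^2(Y)=b_2(Y)$, which is at most $23$ by~\cite{Gu}. In the third
case $\dim\HH^2(Y)=44$. Both contradict Proposition~\ref{HH}.
\end{proof}

Let $\sC_n$ be the category of triples
$$\bigl(x_1\in\Perf(X_{n,U_1}),\quad x_2\in\Perf(X_{n,U_2}),\quad
\sigma_n(x_1|_U)\cong x_2|_U\bigr).$$
Then $\sC_0=\sC$. By Lemma~\ref{local} there are reduction functors
$\sC_n\to\sC_{n-1}$, and we put $\widehat{\sC}=\lim_n\sC_n$. For
$G\in\widehat{\sC}$, we write $G_n$ for its image in $\sC_n$.

Morphism complexes in $\sC_n$ are fiber products of three morphism complexes
between perfect complexes, so they commute with reduction. Hence for
$G,H\in\widehat{\sC}$, the complex $\RHom(G,H)$ is derived $t$-complete, and its
reduction modulo $t$ is $\RHom(G_0,H_0)$. The latter has finite dimensional
total cohomology, so $\RHom(G,H)$ is a perfect complex of $R$-modules.
By Nakayama's lemma, we have:
\begin{itemize}
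\item[(a)] If $\Hom(G_0,H_0)=0$, then $\Hom(G,H)=0$.
\item[(b)] If $\Hom(G_0,H_0[1])=0$, then $\Hom(G,H)\to\Hom(G_0,H_0)$ is
surjective.
\end{itemize}

\begin{step}\label{s2}
Every $G_0\in\sC$ with $\Ext^2(G_0,G_0)=0$ lifts to $\widehat{\sC}$.
In particular every line bundle on $Y$ lifts.
\end{step}
\begin{proof}
This is the usual obstruction theory, and we explain why it applies. By base
change, the definition of $\sC_n$ gives a category $\sC(A)$ for each
connective Artinian dg $R_n$-algebra $A$. Perfect complexes take a pullback
square of such algebras, along maps surjective on $H^0$, to a pullback square
of categories~\cite[\S16.2]{Lu}. So does $A\mapsto\sC(A)$, being a fiber product
of three categories of perfect complexes. We apply this to
$$R_n=R_{n-1}\times_{\CC\oplus\CC[1]}\CC,\qquad
\CC\oplus\CC[1]=\CC\times_{\CC\oplus\CC[2]}\CC.$$
By the first square, a lift $G_{n-1}$ of $G_0$ extends to $\sC_n$ if it induces
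the trivial deformation of $G_0$ over $\CC\oplus\CC[1]$. By the second square,
such deformations are classified by $\Ext^2(G_0,G_0)=0$. The last claim follows
from Step~\ref{s1}.
\end{proof}

Let $V\subset\Gamma$ be a non-empty connected affine open set. Let
$V_n\subset\Gamma_n$ be the open subscheme with the same points, and put
$A_V=\lim_n\oO(V_n)$. This is a noetherian $t$-adically complete ring, flat
over $R$. Its completions at maximal ideals are completed local rings of
(\ref{total}), so it is regular. Since $V$ is connected, $A_V$ is a
\emph{domain}, even if $V$ contains nodes. For another such set $V'\subset V$,
the map $A_V\to A_{V'}$ is flat, hence injective. We also have
$\Perf(A_V)=\lim_n\Perf(V_n)$, see~\cite[\S4]{Bh}.

Take $G\in\widehat{\sC}$, and $k\in\{1,2\}$. If $V\subset U_k$, we apply
$\lambda$ to the components $x_k$ of the objects $G_n$. This gives an object
$$M_k(G,V)\in\Perf(A_V).$$

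\begin{step}\label{s3}
For every $G\in\widehat{\sC}$, the cohomology modules of $M_k(G,V)$ are torsion
$A_V$-modules.
\end{step}
\begin{proof}
The rank of $H^j(M_k(G,V))$ does not change if we shrink $V$. Since
$\Gamma\cap U_k$ is connected, it does not depend on $V\subset\Gamma\cap U_k$.
Let us denote it by $r_k(j)$.

Now we use Lemma~\ref{local}(ii). Computing on $V=\Gamma'\setminus\Sigma$, we
get $r_2(j)=r_1(j)$. Computing on $V=L\setminus\Sigma$, we get
$r_2(j)=r_1(j+2)$. So $r_1$ is periodic. It vanishes for $|j|\gg0$, hence
$r_1=r_2=0$.
\end{proof}

\begin{step}
The contradiction.
\end{step}
\begin{proof}
Fix an ample line bundle $\oO_Y(1)$. By Step~\ref{s2}, $\oO_Y(-m)$ has a lift
$G^m\in\widehat{\sC}$ for each $m\ge0$. Put $V=\Gamma'\setminus\Sigma$.
By Step~\ref{s3}, $M_1(G^m,V)$ becomes acyclic after inverting a non-zero
element of $A_V$. Write this element as $t^{e_m}g_m$ with $g_m\notin tA_V$.
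Since $V$ is an irreducible curve and $\CC$ is uncountable, there is a closed
point $c\in V$ with $g_m(c)\neq0$ for all $m$.

Since $V_n$ is smooth over $R_n$, the point $c$ extends to compatible sections
$c_n\colon\Spec R_n\to V_n$. They define a homomorphism of $R$-algebras
$A_V\to R$, which sends each $g_m$ to a unit. The sheaf
$p_n=\oO_{\PP^1\times c_n}(-1,0)$ on $X_n$ is perfect. It is supported over
$U\setminus L$, so $\sigma_n(p_n)=p_n$. Therefore the triples $(p_n,p_n,\id)$
define an object $P\in\widehat{\sC}$. By Serre duality on $\PP^1$,
$$\RHom(G,P)\cong\bigl(M_1(G,V)\otimes_{A_V}R\bigr)^{\vee}[-1]$$
for every $G\in\widehat{\sC}$. Hence the thick subcategory
$$\nN=\{G\in\widehat{\sC}\mid\RHom(G,P)[t^{-1}]=0\}$$
contains all the $G^m$. On the other hand $P\notin\nN$, because
$t^n\cdot\id$ is not zero on $p_n$.

We show that $P\in\nN$. Take $H\in\widehat{\sC}$, and suppose that
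$H_0\in D^{\le b}(Y)$ for the standard t-structure. By Serre's theorems, for
$m\gg0$ there is a morphism
$$\oO_Y(-m)^{\oplus r}[-b]\to H_0$$
which is surjective on the cohomology sheaf of degree $b$, and moreover
$\Hom(\oO_Y(-m)[-b],H_0[1])=0$. By (b), it lifts to a morphism
$(G^m)^{\oplus r}[-b]\to H$. Its cone $H'$ satisfies
$H'_0\in D^{\le b-1}(Y)$.

Starting from $H=P$ and repeating this, we obtain for every $l$ a triangle
$$G\to P\to H,\qquad G\in\nN,\quad H_0\in D^{\le-l}(Y).$$
Since $Y$ is smooth and $P_0$ is bounded, $\Hom(P_0,H_0)=0$ for $l\gg0$. Then
$\Hom(P,H)=0$ by (a). So $P$ is a direct summand of $G$, and $P\in\nN$.
This contradiction completes the proof of Theorem~\ref{mt}.
\end{proof}

\section{Applications to birational geometry}\label{appl}

Following~\cite{Ku3}, the geometric dimension of a category is the least
dimension of a smooth projective variety in whose derived category it is
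admissible. For a maximal decomposition of the derived category of an
$n$-fold, the Griffiths component consists of the components of geometric
dimension at least $n-1$.

\begin{cor}
The two decompositions of Theorem~\ref{mt} have the Griffiths components
$\{D(X)\}$ and $\{\sC\}$, which are different. Nevertheless $D(X)$ and $\sC$
have the same class in the Grothendieck ring of smooth and proper dg
categories of~\cite{BLL}.
\end{cor}
\begin{proof}
A Calabi-Yau category of dimension four is not admissible in the derived
category of a variety of smaller dimension~\cite[\S5]{Ku4}. So $D(X)$ and $\sC$
have geometric dimension four, while exceptional objects have geometric
dimension zero. The class of a category is additive in semiorthogonal
decompositions, so $[D(X)]+4=[\sC]+4$.
\end{proof}

Finally we turn to rational varieties.

\begin{thm}\label{six}
There is a smooth projective rational sixfold $W$ with semiorthogonal
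decompositions
$$D(W)=\langle D(X),E_1,\dots,E_{28}\rangle
=\langle\sC,E_1',\dots,E_{28}'\rangle,$$
where the $E_i$ and $E_i'$ are exceptional objects. In particular the
orthogonal of an exceptional collection on $W$ is a connected Calabi-Yau
category of dimension $\dim W-2$, which is not the derived category of a smooth
projective variety.
\end{thm}
\begin{proof}
Let $Z$ be the blow-up of $\PP^1\times\PP^5$ along $\PP^1\times L$. The center
has codimension four, so by~\cite{Or}, $D(Z)$ has a full exceptional collection
of length $12+3\cdot4=24$. The strict transform of $X$ in $Z$ is $\tX$, and it
has codimension two. Let $W$ be the blow-up of $Z$ along $\tX$. Then $W$ is
rational, and $D(W)=\langle D(\tX),D(Z)\rangle$. Now we apply Theorem~\ref{mt}.
\end{proof}

\begin{rmk}
Theorem~\ref{six} does not decide the conjecture of~\cite{Ku1}, which concerns
Calabi-Yau categories of dimension two. It shows that the necessity part of that
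conjecture cannot follow from a uniqueness principle for Calabi-Yau components
valid in all dimensions. Our results also do not contradict the conjectures
of~\cite{HL}, which concern a distinguished class of decompositions.
\end{rmk}

\end{document}
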